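\documentclass[11pt]{article}
\usepackage[margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\X}{\mathbb X}
\newcommand{\D}{\mathbb D}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\e}{\varepsilon}
\newcommand{\bd}{\bar\delta}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\bF}{\mathbf F}
\newcommand{\bB}{\mathbf B}
\newcommand{\bM}{\mathbf M}
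\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{The dynamical sine-Gordon model on the plane:\\ global solutions and ergodicity in the full subcritical regime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the dynamical sine-Gordon equation is globally well-posed on $\R^2$ for every $\beta^2<8\pi$, and that it is the limit of its lattice approximations. Suppose that the mass is positive and that the cosine potential has a minimum at the origin. Then, however large the coupling constant is, any two solutions synchronise, and the only invariant measure is the infinite volume sine-Gordon field. For $\beta^2\ge 8\pi$ we show that every coupling of order $\e^{\delta-2}$, $\delta>0$, leads to the stochastic heat equation.

Global bounds in the full subcritical regime were previously available only on the torus. Our main tool is an estimate on the effective nonlinearity which is uniform in the slope of the background field.
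\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

We are concerned with the large scale behaviour of the \emph{sine-Gordon} equation
\begin{equation}\label{e:model}
\partial_t u=\tfrac12\Delta u-m^2u-\lambda\sin(\beta u)+\zeta
\end{equation}
on $\R_+\times\R^2$. Here $m\ge0$, $\lambda\in\R$, $\beta>0$, and $\zeta$ is a space-time white noise. This is the Langevin dynamic of the Euclidean sine-Gordon field. Its solutions are distributions, so the nonlinearity has to be renormalised.

Hairer and Shen \cite{HS} constructed local solutions on the torus for $\beta^2<16\pi/3$. Chandra, Hairer and Shen \cite{CHS} extended this to the whole subcritical range $\beta^2<8\pi$, up to a random explosion time. Explosion on the torus was ruled out slightly above $4\pi$ in \cite{CFW}, below $6\pi$ in \cite{BC}, and for all $\beta^2<8\pi$ by Esquivel and Schwarzfischer \cite{ES}, who compare the solution with solutions started from constants. On the plane, \cite{SZZ} gives global solutions of the generalised parabolic Anderson model for noises of regularity above $1-\sqrt5$. In the present scaling this corresponds to $\beta^2<(\sqrt5-1)4\pi$.

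Here we solve \eqref{e:model} globally on the plane for all $\beta^2<8\pi$. When $m>0$ and $\lambda\ge0$ we also determine its long time behaviour, with no smallness assumption on $\lambda$. For large $\lambda$ the potential $\frac12m^2u^2-\frac\lambda\beta\cos(\beta u)$ has many deep wells, so the second result says that in infinite volume the dynamic leaves all but the central one.

Let us explain the two main points. The first concerns the effective nonlinearity $F_k[\varphi]$ that is obtained by integrating out the scales below $2^{-k}$. A direct estimate deteriorates with $\nabla\varphi$. However, the law of the equation with $\varphi$ replaced by $p\cdot x+\varphi$ is invariant under $(x,\varphi)\mapsto(-x,-\varphi)$. This single symmetry cancels all divergent terms, so $F_k[p\cdot x+\varphi]$ obeys bounds that do not depend on $p$. As a consequence the nonlinearity behaves like a \emph{sublinear} function of the second derivatives of the solution. Weighted a priori bounds then follow from Schauder estimates, without a comparison principle.

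The second point concerns ergodicity. For $\lambda\ge0$ the Gibbs measure satisfies a Gaussian bound, which shows that a boundary field of moderate size cannot magnetise a large disc. To use this for the dynamic, we show that any solution is eventually dominated in the disc by an equilibrium process with an exponentially large boundary field. The sublinear a priori bound then allows us to replace that field by a moderate one.

We now discuss related work and the origin of our tools. The sine-Gordon measure was constructed in finite volume for all $\beta^2<8\pi$ in \cite{Pel,BRV}; see also \cite{Mey}. On the plane it was constructed for $\beta^2<6\pi$ in \cite{GM}, where the Osterwalder--Schrader axioms are verified at small coupling. Radu \cite{Rad}, extending \cite{BB}, proves a log-Sobolev inequality for all $\beta^2<8\pi$ which is uniform in the volume at small coupling. Synchronisation on the torus is studied in \cite{RAS}. Infinite volume ergodicity for $\Phi^4$ models at high temperature is proved in \cite{BDW,DHYZ}.

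Our effective nonlinearity is a version of the one in the renormalisation group and flow approaches of Kupiainen \cite{Kup} and Duch \cite{Duc}. The charge and parity cancellations go back to \cite{HS,CHS}. Our decomposition of the noise is in the spirit of \cite{BGM,BT}, and the use of exponential weights for uniqueness is in the spirit of \cite{HL}. The Gaussian bound is due to Fr\"ohlich and Park \cite{FP}. Deducing uniqueness for a ferromagnet from its response to an external field is classical \cite{LML}, as is coupling monotone processes by ordering them \cite{DF,BS}. We prove all the stochastic estimates that we use, since we need them on the lattice, with a slope, and with stretched exponential tails.

The rest of this section states the results and fixes notation. Section~\ref{s:force} defines the effective nonlinearity and states the main estimate, Theorem~\ref{t:force}. Well-posedness is deduced from it in Section~\ref{s:apriori}, and ergodicity in Section~\ref{s:erg}. Theorem~\ref{t:force} is proved in Section~\ref{s:stoch}. The appendix contains the linear estimates.

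\subsection{Main results}

Let $\rho$ be a smooth compactly supported function on $\R\times\R^2$ with integral one which is even in $x$. Set $\rho_\e(t,x)=\e^{-4}\rho(\e^{-2}t,\e^{-1}x)$, $\zeta_\e=\rho_\e*\zeta$ and $\cL=\partial_t-\frac12\Delta+m^2$. We consider
\begin{equation}\label{e:approx}
\cL u_\e=-c_\e\sin(\beta u_\e)+\zeta_\e,\qquad u_\e(0)=u_0 .
\end{equation}
We also consider the \emph{lattice version} of \eqref{e:approx}. There space is $\e\Z^2$, $\Delta$ is the nearest neighbour Laplacian, and $\zeta_\e$ is white noise for the measure that gives mass $\e^2$ to each site. In both cases the noise and the data may be periodic with period $L$, and $L=\infty$ denotes the non-periodic case.

Let $X_\e$ solve \eqref{e:approx} with $c_\e=0$. For fixed $\e$ the nonlinearity is bounded and Lipschitz, so there is a unique mild solution for which $w_\e=u_\e-X_\e$ is bounded on bounded time intervals. Let $\sigma_\e^2$ be the pointwise variance of the stationary solution of $(\partial_t-\frac12\Delta+1)Y=\zeta_\e$ with $L=\infty$, and set
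\[
C_\e=e^{\beta^2\sigma_\e^2/2}\asymp\e^{-\beta'},\qquad \beta'=\frac{\beta^2}{4\pi}.
\]

For $\eta<0$, let $\cX^\eta$ be the space of tempered distributions with
\[
\|u_0\|_\eta=\sup_{0<t\le1}\,\sup_x\,t^{-\eta/2}\la x\ra^{-2}\,|e^{t\Delta/2}u_0(x)|<\infty .
\]
This is the H\"older--Besov space $\mathcal C^\eta$ with quadratic growth allowed. We use the same definition on the lattice. We write $u_0^\e\to u_0$ if the norms $\|u_0^\e\|_\eta$ are bounded and $e^{t\Delta/2}u_0^\e\to e^{t\Delta/2}u_0$ locally uniformly for each $t>0$. Every $u_0\in\cX^\eta$ has such lattice approximations as $\e\to0$ and $L\to\infty$, obtained by mollifying, cutting off and restricting.

\begin{theorem}\label{t:main}
Let $\beta^2<8\pi$, $m\ge0$, $c_\e/C_\e\to\lambda\in\R$, and $u_0\in\cX^\eta$ with $2-16\pi/\beta^2<\eta<0$. On the plane, and on any torus, $w_\e$ converges in probability, locally uniformly on $[0,\infty)\times\R^2$, to a limit $w$ which does not depend on $\rho$.

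The process $u=\lim u_\e$ is a Markov process on $\cX^\eta$. It is also the limit in law of the lattice dynamics whenever $\e\to0$, the periods converge in $(0,\infty]$ to that of $u$, and $u_0^\e\to u_0$.
\end{theorem}

The main theorem of \cite{CHS} is the local in time statement for the mollified equation on the torus, with $m=0$, a particular $\lambda<0$, and $\eta>\beta^2/8\pi-1$. Our range of $\eta$ is more than twice as long.

\begin{theorem}\label{t:erg}
In the setting of Theorem~\ref{t:main} on the plane, let $m>0$ and $\lambda\ge0$.
\begin{enumerate}
\item Any two solutions with data in $\cX^\eta$ and the same noise satisfy $u(t)-u'(t)\to0$ as $t\to\infty$, locally uniformly in space, in probability.
\item There is exactly one invariant probability measure $\mu$ on $\cX^\eta$. It is reversible, and it is the limit of the periodic lattice Gibbs measures with $c_\e=\lambda C_\e$ as $\e\to0$ and $L\to\infty$ at any relative speed.
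\item The measure $\mu$ is Euclidean invariant, reflection positive and mixing under translations. For every test function $g$,
\[
\mu(e^{\la\varphi,g\ra})\le e^{\frac12\la g,(2m^2-\Delta)^{-1}g\ra}.
\]
\end{enumerate}
\end{theorem}

Our method also confirms, up to an arbitrarily small power of $\e$, the triviality anticipated in \cite{HS,CHS}.

\begin{theorem}\label{t:triv}
Let $\beta^2\ge8\pi$ and $|c_\e|\lesssim\e^{\delta-2}$ for some $\delta\in(0,2)$. Let $u_0\in\cX^\eta$ with $-2\delta/(2-\delta)<\eta<0$. Then $w_\e\to0$ in probability, locally uniformly on $[0,\infty)\times\R^2$.
\end{theorem}

\begin{remark}
We do not obtain an exponential rate in Theorem~\ref{t:erg}, and so we do not prove a mass gap at large coupling. The sign of $\lambda$ is used only in Lemma~\ref{l:gauss}. For $\lambda<0$ the potential can have two global minima, and one does not expect uniqueness in general. Theorem~\ref{t:triv} leaves open the case $c_\e=\e^{-2+o(1)}$; see \cite{Bha} for the static theory at $\beta^2=8\pi$.
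\end{remark}

\subsection{Preliminary notation}

\subsubsection{Standing assumptions}
To cover all three theorems, we fix $\delta\in(0,2)$ and $\eta$ such that
\begin{equation}\label{e:standing}
\delta\ge2-\beta',\qquad |c_\e|\lesssim\e^{\delta-2},\qquad c_\e/C_\e\to\lambda,\qquad -\tfrac{2\delta}{2-\delta}<\eta<0 .
\end{equation}
In the subcritical case $\delta=2-\beta'$, while in Theorem~\ref{t:triv} one has $\lambda=0$. We then fix $\bd\in(0,\delta)$ such that
\[
\theta=1-\tfrac14(2-\eta)(2-\bd)>0 .
\]
Constants $c,C$ are uniform in small $\e$ and in $L\in[L_0,\infty]$, where $L_0$ is a large constant. Smaller tori reduce to this case by rescaling.

We say that random variables $Z$ have \emph{stretched exponential tails} if $\|Z\|_{L^s}\le Cs^C$ for all $s\ge2$. Equivalently, $\PP(|Z|>s)\le Ce^{-s^c}$. For a random field this refers to its suprema over unit balls, uniformly in the centre.

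\subsubsection{Space-time scaling and norms}
For $z=(t,x)$ let $|z|=|t|^{1/2}\vee|x|$, and let $B(z,s)$ be the corresponding ball. For a multi-index $\alpha$ let $|\alpha|=2\alpha_0+\alpha_1+\alpha_2$. An integer $r$, depending only on $\delta$, is chosen in Section~\ref{s:stoch}. For a function $\varphi$ and a distribution $f$ we set
\begin{gather*}
\|\varphi\|_{k,B}=\max_{|\alpha|\le r}2^{-k|\alpha|}\sup_B|\partial^\alpha\varphi|,\qquad
[\varphi]_{k,B}=\max_{1\le|\alpha|\le r}2^{-k(|\alpha|\vee2)}\sup_B|\partial^\alpha\varphi|,\\
|f|_{k,z}=16^k\sup\{|f(\phi)|:\ \operatorname{supp}\phi\subset B(z,2^{-k}),\ \|\phi\|_k\le1\}.
\end{gather*}
We omit $B$ when it is the whole space or is clear from the context. Note that $[\varphi]_k\le1$ allows a gradient as large as $4^k$. A partition of unity shows that
\begin{equation}\label{e:coarse}
|f|_{j,z}\lesssim\sup_{z'\in B(z,2^{1-j})}|f|_{k,z'}\qquad(j\le k).
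\end{equation}

\subsubsection{The lattice}
We write $\X$ for $\R^2$ or $\e\Z^2$, and $dz$ for the Haar measure on $\R\times\X$. A function $f$ on the lattice defines the distribution $f\,dz$. When we differentiate a lattice function, we first extend it by a fixed linear interpolation of range $O(\e)$. We choose one that commutes with lattice translations and with $x\mapsto-x$, and that reproduces polynomials up to a large degree $\bar r=\bar r(\delta)$. For instance, patch Lagrange interpolants with a partition of unity. Derivatives up to order $\bar r$ are then bounded by nearby finite differences.

\section{The sine-Gordon effective nonlinearity}\label{s:force}

\subsection{Multiscale decomposition}
The three lemmas of this subsection are proved in Appendix~\ref{s:app}. The first two hold with $\bar r\gg r$ derivatives in place of $r$. Define $J$ by $C_0\e\le2^{-J}<2C_0\e$, with $C_0$ large. We also allow $\e=0$, meaning $\X=\R^2$, $\zeta_\e=\zeta$ and $J=\infty$.

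Let $G$ be the fundamental solution of $\cL$ and $P_t$ its semigroup. Fix a smooth $\chi$, even in $x$, supported in $B(0,1)$ and equal to one on $B(0,\frac12)$. For $0\le k\le J$ set
\[
G_{>k}=\chi(4^kt,2^kx)\,G,\qquad G_{\le k}=G-G_{>k},\qquad S_k=\cL G_{\le k}=\delta_0-\cL G_{>k}.
\]
Set also $G_k=G_{>k-1}-G_{>k}$ for $1\le k\le J$, and $G_{J+1}=G_{>J}$. The kernels $G_k$ and $S_k$ are even in $x$ and supported in $B(0,C2^{-k})$.

\begin{lemma}\label{l:kernels}
For $k\le J$ and fixed $a\in(0,\frac14]$,
\begin{equation}\label{e:heat}
|\partial^\alpha G_{\le k}(z)|\lesssim\big((|z|+2^{-k})\wedge1\big)^{-2-|\alpha|}e^{(a^2-m^2)t-a|x|}\mathbf 1_{t\ge0}.
\end{equation}
Moreover $\|G_k\|_k\lesssim4^k$, $\|S_k\|_k\lesssim16^k$ and $\|G_{J+1}\|_{L^1}\lesssim4^{-J}$. For fixed $k$ the lattice kernels converge to the continuum ones as $\e\to0$.
\end{lemma}

\begin{lemma}\label{l:noise}
On an extended probability space one has $\zeta_\e=\zeta_0+\cL\Phi$ with $\Phi=\sum_{k=1}^{J+1}\Phi_k$. Here $\zeta_0,\Phi_1,\Phi_2,\dots$ are independent stationary centred Gaussian fields with the following properties.
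\begin{enumerate}
\item Their covariances are even in $x$. That of $\Phi_k$ has range $C2^{-k}$, and that of $\zeta_0$ has range $C$. Their laws on balls of radius $L_0/4$ do not depend on $L$.
\item The variables $\|\zeta_0\|_{0,B(z,1)}$ and $\|\Phi_k\|_{k,B(z,2^{-k})}$, $k\le J$, have uniform Gaussian tails.
\item With $v_k=\E\Phi_k(0)^2$, one has $\sum_{j<l\le k}v_l=\frac{\log2}{2\pi}(k-j)+O(1)$ for $0\le j<k\le J+1$.
\item As $\e\to0$, $\sigma_\e^2-\sum_lv_l$ has a limit which does not depend on the regularisation. The fields $\zeta_0$ and $\Phi_k$ converge locally, with their derivatives, to those for $\e=0$. The convergence is in probability for the mollified equation and in law for the lattice.
\end{enumerate}
\end{lemma}

We can now write
\begin{equation}\label{e:split}
u_\e=\Phi+h+w,\qquad h=P_tu_0+h_0,\qquad h_0(t)=-P_t\Phi(0)+\int_0^tP_{t-s}\zeta_0(s)\,ds .
\end{equation}

\begin{lemma}\label{l:linear}
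For $|\alpha|\le r$ and $t>0$,
\[
|\partial^\alpha P_tu_0(x)|+|\partial^\alpha h_0(z)|\le\Big(C\|u_0\|_\eta\,e^{-m^2t}(\la x\ra^2+t)+\cN_0(z)\Big)(t\wedge1)^{(\eta-|\alpha|)/2}.
\]
The field $\cN_0$, divided by $1+t$ if $m=0$, has stretched exponential tails. The norms $\|\Phi(t)\|_\eta$ are tight. If the fields of Lemma~\ref{l:noise} converge in probability and $u_0^\e\to u_0$, then $h$ converges in probability, locally on $\{t>0\}$, with its derivatives.
\end{lemma}

\subsection{The effective nonlinearity and the main estimate}
Let $N=\lceil2/\delta\rceil$. For $\e>0$ we define functionals
\[
F_k^s[\varphi]=\sum_{n=1}^Ns^nF_k^{(n)}[\varphi],\qquad 0\le k\le J+1,
\]
of a real function $\varphi$. We start from $F^s_{J+1}[\varphi]=-s\,c_\e\sin(\beta\varphi)$ and require that, as $s\to0$,
\begin{equation}\label{e:flow}
H_k^s[\varphi]:=F^s_{k-1}\big[\varphi-\Phi_k-G_k*F_k^s[\varphi]\big]-F^s_k[\varphi]=O(s^{N+1}).
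\end{equation}
The coefficient of $s^n$ in this identity expresses $F^{(n)}_{k-1}$ through $F_k$ and the $F_{k-1}^{(n')}$ with $n'<n$. So the functionals are uniquely determined. We write $F_k$ and $H_k$ for their values at $s=1$, and $D$ for the derivative in $\varphi$.

\begin{theorem}\label{t:force}
There are a constant $K$ and a random field $\cN\ge1$ with stretched exponential tails such that the following holds. Let $k\le J$, $|z'-z|\le1$ and $B=B(z',K2^{-k})$. Let $M\ge1$ and $[\varphi]_{k,B}\le M$, and put $\mathcal P=(KM\cN(z)(1+k))^K$. Then $\|\Phi_k\|_{k,B}\le\mathcal P$, and
\begin{align}
|D^iF_k[\varphi](\psi_1,\dots,\psi_i)|_{k,z'}&\le\mathcal P\,2^{k(2-\delta)}\textstyle\prod_l\|\psi_l\|_{k,B},\qquad i\le2,\label{e:Fbound}\\
|D^iH_k[\varphi](\psi_1,\dots,\psi_i)|_{k,z'}&\le\mathcal P\,2^{-k\delta}\textstyle\prod_l\|\psi_l\|_{k,B},\qquad i\le1 .\label{e:Hbound}
\end{align}
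For every continuous $\varphi$ one has $\sup|H_{J+1}[\varphi]|\lesssim2^{-J\delta}$.

If $\e\to0$ and the $\Phi_k$ converge in probability, then each $F_k[\varphi]$ converges in probability as a distribution, uniformly over $\varphi$ in locally bounded subsets of $C^r$. The limits depend on the approximation only through $\lambda$, and they vanish if $\lambda=0$. They satisfy \eqref{e:flow}, \eqref{e:Fbound} and \eqref{e:Hbound} with $\e=0$.
\end{theorem}

The proof is given in Section~\ref{s:stoch}.

\section{A priori bounds and proof of the main result}\label{s:apriori}

\subsection{A local estimate}
Let $h$ be a given function which is smooth for $t>0$. Set $f=\cL w$ and
\[
\varphi_k=\sum_{l\le k}\Phi_l+h+S_k*w,\qquad \cR_k=f-F_k[\varphi_k].
\]

\begin{definition}
For $\e>0$, we call $w$ a \emph{solution} if $f=-c_\e\sin\beta(\Phi+h+w)$ for $t>0$. For $\e=0$, we call a continuous $w$ a \emph{solution} if $|\cR_k|_{k,z}\to0$ as $k\to\infty$, locally uniformly on $\{t>0\}$.

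We call $w$ \emph{flat at $(j,z)$} if $|w-c-p\cdot x|\le1$ on $B(z,C_12^{-j})$ for some $c\in\R$ and $|p|\le4^j$. Here $C_1$ is a large constant.
\end{definition}

Flatness at $(j,z)$ implies flatness at $(k,z)$ for all $k\ge j$.

\begin{lemma}\label{l:local}
There is $C_2$ with the following property. Let $j\le J$ and $2^j\ge(C_2\cN(z))^{C_2}$. Assume that $B=B(z,C_12^{-j})\subset\{t>0\}$ and $[h]_{j,B}\le j$. If a solution $w$ is flat at $(j,z)$, then for $j\le k\le J$
\begin{equation}\label{e:local}
|\cR_k|_{k,z}\le2^{-k\bd},\qquad|f|_{k,z}\le2^{k(2-\bd)}.
\end{equation}
If $\e=0$ and $w'$ is a second such solution with the same $h$, then
\begin{equation}\label{e:localdiff}
|f-f'|_{k,z}\le2^{k(2-\bd)}\sup_B|w-w'| .
\end{equation}
\end{lemma}

\begin{proof}
Let $U_k=B(z,C_3(2^{1-j}-2^{-k}))$, where $K\ll C_3\ll C_1$. Since $S_k$ is even in $x$, it maps $c+p\cdot x$ to a bounded multiple of itself. Flatness therefore gives $[S_k*w]_k\lesssim1$ for $k\ge j$. Hence $[\varphi_k]_k\le(C\cN(z)(1+k))^C$ on $B(z,C_12^{-j-1})$. If $C_2$ is large, every factor $(C\cN(z)(1+k))^C2^{-k\delta}$ met below is at most
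\[
\gamma_k=2^{-k(\delta+\bd)/2}.
\]

Since $S_k-S_{k-1}=\cL G_k$, we have
\[
\varphi_k-\Phi_k-G_k*F_k[\varphi_k]=\varphi_{k-1}+G_k*\cR_k .
\]
By the definition of $H_k$,
\begin{equation}\label{e:rem}
\cR_{k-1}-\cR_k=\int_0^1DF_{k-1}[\varphi_{k-1}+s\,G_k*\cR_k](G_k*\cR_k)\,ds-H_k[\varphi_k].
\end{equation}
By \eqref{e:Fbound}, both ends of the segment in this integral have $[\,\cdot\,]_{k-1}\le(C\cN(z)(1+k))^C$. By convexity so does every point on it.

Put $\tau_k=\sup_{z'\in U_k}|\cR_k|_{k,z'}$. Then $\|G_k*\cR_k\|_k\lesssim4^{-k}\tau_k$ at distance at least $C2^{-k}$ from the complement of $U_k$. Summing \eqref{e:rem} and using \eqref{e:coarse} and Theorem~\ref{t:force}, we find
\[
\tau_i\lesssim\tau_{J'}+\sum_{i<k\le J'}\gamma_k(\tau_k+1),\qquad j\le i\le J'\le J .
\]
If $\e>0$, then $\cR_J=-H_{J+1}[\Phi+h+w]$, so $\tau_J\lesssim2^{-J\delta}$, and we take $J'=J$. If $\e=0$, we let $J'\to\infty$. As $\sum_{k>j}\gamma_k$ is small, we get first $\sup_k\tau_k\le1$ and then $\tau_k\lesssim\gamma_k$. Together with \eqref{e:Fbound} this gives \eqref{e:local}, the constants being absorbed because $j$ is large.

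For the last claim let $d=\sup_B|w-w'|$, so that $\|\varphi_k-\varphi_k'\|_k\lesssim d$. Let $\tau'_k$ be defined like $\tau_k$, with $\cR_k-\cR_k'$ in place of $\cR_k$. Subtract the two versions of \eqref{e:rem}, and use $\tau_k\le1$ and the bounds on $DF$, $D^2F$ and $DH$. This gives
\[
\tau'_i\lesssim\sum_{k>i}\gamma_k(\tau'_k+d),
\]
so $\tau_k'\lesssim\gamma_kd$. One more use of \eqref{e:Fbound} yields \eqref{e:localdiff}.
\end{proof}

\subsection{Weighted a priori bounds}
Fix $a$ in \eqref{e:heat} so that $2a^2<m^2$ if $m>0$, and $2a^2<1-\bd/2$ if $m=0$. Let $\nu=a^2/2$. A \emph{weight} is a locally Lipschitz function $\Lambda\ge1$ on $\{t\ge0\}$ such that $|\nabla\log\Lambda|\le\nu$ and
\[
|\partial_t\log\Lambda|\le\nu\quad\text{if }m>0,\qquad\partial_t\log\Lambda=1\quad\text{if }m=0 .
\]
To a weight we associate a length scale and a size for the nonlinearity:
\[
\ell=\Lambda^{-1/2}(t\wedge1)^{(2-\eta)/4},\qquad \Xi=\ell^{\bd-2}=\Lambda^{1-\bd/2}(t\wedge1)^{\theta-1}.
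\]
Let $j(z)$ be the least integer with $2^{-j(z)}\le\ell(z)$. We assume that, for $t>0$,
\begin{equation}\label{e:H}
\Lambda\ge(C_2\cN)^{2C_2},\qquad|\partial^\alpha h|\le\Lambda\,(t\wedge1)^{(\eta-|\alpha|)/2}\quad(1\le|\alpha|\le r).
\end{equation}
For large $C_2$ it follows that $\ell^2\ll t\wedge1$, and that $\ell$ varies by at most a factor two on $B(z,2C_1\ell(z))$. It also follows that $[h]_{j(z)}\lesssim1$ on this ball. So all hypotheses of Lemma~\ref{l:local} other than flatness hold for $j=j(z)$, provided that $j(z)\le J$.

\begin{proposition}\label{p:apriori}
Let $\e>0$, assume \eqref{e:H}, and let $w=G*(\mathbf 1_{t>0}f)$ be a solution. Then $w$ is flat at $(j(z),z)$ whenever $j(z)\le J$, and
\begin{equation}\label{e:apriori}
|w|\lesssim\Lambda^{1-\bd/2}(t\wedge1)^{\theta/2}.
\end{equation}
Up to an error $O(\e^{\bd})$, $w$ has a modulus of continuity near $z$ that depends only on $\ell(z)$.
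\end{proposition}

\begin{proof}
The flatness claim is vacuous for the weight $4^i\Lambda$ when $i>J$. So it suffices to prove the proposition for $\Lambda$, assuming the flatness claim for $4\Lambda$, with constants that do not depend on the weight.

Under this assumption, Lemma~\ref{l:local}, \eqref{e:coarse} and the bound $|f|\le|c_\e|$ give
\begin{equation}\label{e:fsize}
|f|_{k,z}\lesssim2^{k(2-\bd)}\quad(j(z)\le k\le J),\qquad|f(z)|\lesssim\Xi(z)\quad(j(z)>J).
\end{equation}
Fix $z$, let $j=j(z)\wedge J$, and write $w=G_{>j}*f+G_{\le j}*f$, with $f=0$ for $t\le0$.

If $j=j(z)$, then on $B(z,C_12^{-j})$ we have $\|G_k*f\|_k\lesssim2^{-k\bd}$ for $j<k\le J$, and $|G_{J+1}*f|\lesssim2^{-J\bd}$. Hence on this ball
\begin{equation}\label{e:small}
|G_{>j}*f|\lesssim2^{-j\bd}\le(t\wedge1)\,\Xi(z).
\end{equation}
If $j<j(z)$, then $|G_{>j}*f|(z)\lesssim(t\wedge1)\Xi(z)$ follows directly from $|f|\le|c_\e|\lesssim\Xi(z)$.

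For the second term, take a partition of unity $(\chi_y)$ of $\{t>0\}$ with bounded overlap, such that $\chi_y$ is supported in $B(y,2^{-j(y)})$ and $\|\chi_y\|_{j(y)}\lesssim1$. Since $\ell$ varies slowly, $\ell(y)\lesssim|z-y|+2^{-j}$. Thus the kernel $\partial^\alpha G_{\le j}(z-\cdot)$ is smooth at scale $\ell(y)$ on the support of $\chi_y$. Applying \eqref{e:fsize} to each piece and using \eqref{e:heat}, we obtain for $|\alpha|\le2$
\[
|\partial^\alpha G_{\le j}*f|(z)\lesssim\int_{0<t'<t+t\wedge1}\frac{e^{(a^2-m^2)(t-t')-a|x-x'|}}{((|z-z'|+2^{-j})\wedge1)^{2+|\alpha|}}\,\Xi(z')\,dz' .
\]
By the choice of $a$ and $\nu$, the exponential absorbs the ratio $(\Lambda(z')/\Lambda(z))^{1-\bd/2}$ and remains integrable. The singularity $(t')^{\theta-1}$ is integrable as well. Splitting the integral at $t'=t/2$, we find
\begin{equation}\label{e:large}
|G_{\le j}*f|(z)\lesssim\Lambda(z)^{1-\bd/2}(t\wedge1)^{\theta/2},\qquad
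|\partial^\alpha G_{\le j}*f|(z)\lesssim j\,\Xi(z)\quad(|\alpha|=1,2).
\end{equation}
This proves \eqref{e:apriori}.

If $j=j(z)$, the second bound in \eqref{e:large} holds throughout $B(z,C_12^{-j})$. By Taylor's formula and \eqref{e:small}, $w$ is within $Cj2^{-j\bd}$ of an affine function of $x$ on this ball, and the slope is at most $Cj2^{j(2-\bd)}$. Since $j$ is large, $w$ is flat. The modulus of continuity follows from \eqref{e:large} and the bounds on the $G_k*f$.
\end{proof}

\subsection{Uniqueness}
Let $\nu_0=\nu$ if $m>0$ and $\nu_0=1$ if $m=0$. For $A,R\ge1$, the function
\[
\Lambda_{A,R}=Ae^{\nu_0t}(R+\nu|x|/2)^2
\]
is a weight.

\begin{lemma}\label{l:unique}
Let $\e=0$ and let $\Lambda_{A,1}$ satisfy \eqref{e:H}. There is at most one solution which satisfies \eqref{e:apriori} and is flat at $(j(z),z)$ for all $z$ with $t>0$.
\end{lemma}

\begin{proof}
Let $d=w-w'$ be the difference of two such solutions. Fix $T$ and let $R$ be large. Constants may depend on $A$ and $T$. We define $\ell$, $\Xi$ and $j(z)$ using $\Lambda_{A,R}$, so that $\ell\le1/R$. Set
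\[
\varkappa=R^{1-\bd/4},\qquad\varrho(t)=K_1\varkappa^2(t\wedge1)^{\theta-1},\qquad\omega(z)=\exp\Big(\varkappa|x|+\int_0^t\varrho\Big),
\]
where $K_1$ is chosen below. By \eqref{e:apriori}, $\Sigma=\sup|d|/\omega$ is finite. Since $\varkappa\ell\le1$ and $\varrho\ell^2\le1$, the function $\omega$ varies by a bounded factor on $B(z,C\ell(z))$. So \eqref{e:localdiff} gives
\[
|f-f'|_{k,z}\lesssim2^{k(2-\bd)}\,\Sigma\,\omega(z),\qquad k\ge j(z).
\]

We have $d=G*(f-f')$, where the convolution is summed over the partition $(\chi_y)$. To see this, multiply $d$ by a cutoff that vanishes near $t=0$, and remove the cutoff using \eqref{e:apriori}.

Let $t\le T$, $|x|\le R$ and $j=j(z)$. The contribution of $G_{>j}$ to $d(z)$ is $O(R^{-\bd}\Sigma\omega(z))$. For $G_{\le j}$ we argue as in Proposition~\ref{p:apriori}, now with the Gaussian bound
\[
|\partial^\alpha G_{\le j}(t,x)|\lesssim2^{j|\alpha|}\,p_{C(t+4^{-j})}(x)\mathbf 1_{t\ge0},
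\]
where $p_s$ is the heat kernel. For $t'\le2t$ we have
\[
\ell(z')\lesssim\ell(z),\qquad\Xi(z')\lesssim R^{2-\bd}e^{\varkappa|x-x'|}(t'\wedge1)^{\theta-1}.
\]
Also $\int p_s(y)e^{2\varkappa|y|}dy\lesssim e^{C\varkappa^2s}$. For $K_1$ large, the contribution of $G_{\le j}$ is therefore at most a constant times
\[
\Sigma\omega(z)R^{2-\bd}\int_0^{t+C4^{-j}}(t'\wedge1)^{\theta-1}\exp\Big(C\varkappa^2(t-t')-\int_{t'}^t\varrho\Big)dt'\lesssim\Sigma\omega(z)R^{2-\bd}\varkappa^{-2}=\Sigma\omega(z)R^{-\bd/2}.
\]

Hence $|d|/\omega\le\Sigma/2$ on $\{t\le T,\ |x|\le R\}$, and $\Sigma$ equals the supremum over the complement of this set. As $\varkappa R\gg\varkappa^2$, \eqref{e:apriori} gives $\Sigma\lesssim R^2\exp(-\int_0^T\varrho)$. For fixed $z$ with $t<T$ we conclude that
\[
|d(z)|\lesssim R^2\exp\big(\varkappa|x|-K_1\varkappa^2(T-t)\big),
\]
which tends to zero as $R\to\infty$.
\end{proof}

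\subsection{Proof of the main result}
\begin{proof}[Proof of Theorems~\ref{t:main} and~\ref{t:triv}]
Take a sequence of approximations with $\e_n\to0$ and converging initial data. In the lattice case, use Skorokhod's theorem to make the fields of Lemma~\ref{l:noise} converge almost surely. After passing to a subsequence, $h$ and all the $F_k$ converge almost surely as well.

Let $A_n$ be the least $A$ for which $\Lambda_{A,1}$ satisfies \eqref{e:H} for the $n$th approximation. By Lemma~\ref{l:linear}, the tails of $\cN$ and a union bound over unit balls, the $A_n$ are tight. For the same reason the corresponding constant for $\e=0$ is almost surely finite.

Fix a realisation and a subsequence along which $A_n\le A$. By Proposition~\ref{p:apriori}, a further subsequence of $w_{\e_n}$ converges locally uniformly on $\{t\ge0\}$ to a continuous function $w$. Along it, $f$ and $F_k[\varphi_k]$ converge as distributions. Flatness, \eqref{e:apriori} and \eqref{e:local} all pass to the limit. So $w$ is a solution of the kind considered in Lemma~\ref{l:unique}, after increasing $A$ if necessary. It is therefore determined by $\lambda$, $u_0$ and the limiting fields.

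It follows that for each $A$, almost surely,
\[
\mathbf 1_{A_n\vee A_{n'}\le A}\operatorname{dist}(w_{\e_n},w_{\e_{n'}})\to0\qquad(n,n'\to\infty),
\]
for any distance that metrises locally uniform convergence. By tightness of the $A_n$, the sequence converges in probability. The limit is the same for every subsequence and every regularisation. If $\lambda=0$, then $F_k=0$ for $\e=0$, so the solution is $w=0$. This proves Theorem~\ref{t:triv}.

Finally, the norms $\|u_\e(s)\|_\eta$ are tight for each $s$, by Lemma~\ref{l:linear} and \eqref{e:apriori}. The lattice dynamics are Markov, and we have shown that their laws converge whenever their initial data do. So the Markov property passes to the limit.
\end{proof}

\section{Ergodicity}\label{s:erg}
In this section $m>0$ and $c_\e=\lambda C_\e\ge0$. Until Section~\ref{s:ergproof} we work on a finite lattice torus, and $|x|$ is the distance to the origin in the torus. All constants are uniform in $\e$ and $L$.

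\subsection{Gibbs measures and external fields}
If a time-independent field $b$ is added to the right hand side of \eqref{e:approx}, the dynamic is a nondegenerate finite dimensional diffusion. It converges in law to its reversible measure
\[
\mu^b(d\varphi)\propto\exp\Big(-\int\big(\tfrac12|\nabla\varphi|^2+m^2\varphi^2-\tfrac{2c_\e}\beta\cos(\beta\varphi)-2b\varphi\big)\Big)d\varphi .
\]

The off-diagonal entries of $\Delta$ are nonnegative, so the \emph{comparison principle} holds. Namely, two solutions with the same noise remain ordered in a set $\D$ if their initial values and fields are ordered in $\D$ and their values on the outer boundary $\partial\D$ are ordered at all times. Applying this with frozen boundary values shows that the conditional law of $\varphi|_{\D}$ under $\mu^b$ is stochastically increasing in $\varphi|_{\partial\D}$ and in $b|_{\D}$.

The first bound below is due to \cite{FP}. We include the short proof.

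\begin{lemma}\label{l:gauss}
Let $\mathcal C=(2m^2-\Delta)^{-1}$. Then
\[
\mu^0(e^{\la\varphi,g\ra})\le e^{\frac12\la g,\mathcal Cg\ra},\qquad\mu^b(\la\varphi,g\ra)\le2m^{-2}\|g\|_2\|b\|_2 .
\]
\end{lemma}

\begin{proof}
For $\varphi$ Gaussian with covariance $\mathcal C$, let
\[
Z(\psi)=\E\exp\Big(\frac{2c_\e}\beta\int\cos\beta(\varphi+\psi)\Big).
\]
A shift of $\varphi$ gives $\mu^0(e^{\la\varphi,g\ra})=e^{\frac12\la g,\mathcal Cg\ra}Z(\mathcal Cg)/Z(0)$. Expanding the exponential writes $Z(\psi)$ as a combination of phases $e^{i\beta\sum\sigma_l\psi(x_l)}$, $\sigma_l=\pm1$. The coefficients are nonnegative because $c_\e\ge0$. Hence $Z(\psi)\le Z(0)$, which is the first bound.

By symmetry and Jensen's inequality, $\mu^0(e^{2\la\varphi,b\ra})\ge1$. Therefore
\[
s\,\mu^b(\la\varphi,g\ra)\le\log\mu^0(e^{\la\varphi,sg+2b\ra})\le\frac{\|sg+2b\|_2^2}{4m^2},
\]
and we take $s=2\|b\|_2/\|g\|_2$.
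\end{proof}

Let $\bar X$ be the stationary solution of $\cL\bar X=\zeta_\e$. For a smooth function $Y$ set
\[
\cM Y(z)=\sup_{z'}e^{-\nu(|t-t'|+|x-x'|)}\max_{|\alpha|\le r}|\partial^\alpha Y(z')| .
\]

\begin{lemma}\label{l:longtime}
For each $t_0$ there is a random field $\cZ_{t_0}$, which depends only on the fields of Lemma~\ref{l:noise} and has stretched exponential tails uniformly in $t_0$, such that the following holds almost surely. Let $\|u_0\|_\eta\le A$, let $Y$ be smooth, and let
\[
\cL u=-c_\e\sin(\beta u)+\zeta_\e+\cL Y\quad(t>t_0),\qquad u(t_0)=u_0+Y(t_0).
\]
Then, for $t\ge t_0+C\log(2+A\la x\ra)$,
\begin{equation}\label{e:longtime}
|u-\bar X-Y|(z)\le\cZ_{t_0}(z)+C\,\cM Y(z)^{1-\bd/2}.
\end{equation}
\end{lemma}

\begin{proof}
We may take $t_0=0$. Apply Proposition~\ref{p:apriori} with $h=P_tu_0+h_0+Y$ and
\[
\Lambda(z)=C\sup_{z':\,t'>0}e^{-\nu(|t-t'|+|x-x'|)}(\cN^{2C_2}+\cN_0)(z')+\cM Y(z)+CAe^{-\nu t}(1+\nu|x|/2)^2 .
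\]
This is a weight, and it satisfies \eqref{e:H} by Lemma~\ref{l:linear}. Its first term has stretched exponential tails, by a union bound. Its last term is bounded at the times considered. It remains to note that $u-\bar X-Y=w+P_tu_0-P_t\bar X(0)$. At these times the second term is bounded and the third has Gaussian tails.
\end{proof}

\subsection{Decay of the magnetisation}

\begin{proposition}\label{p:mag}
Let $A,\kappa>0$ and let $\phi\ge0$ be a test function. There are $T$ and $L_1$, independent of $\e$, such that
\[
|\E\la u(t),\phi\ra|\le\kappa
\]
for all $t\ge T$, all $L\ge L_1$, and all solutions of the lattice equation with $\|u_0\|_\eta\le A$.
\end{proposition}

\begin{proof}
By the symmetry $u\mapsto-u$ it suffices to prove the upper bound. Let $R$ be large, let $L\ge12R$, and let $\D_s$ be the set of sites with $|x|\le s$. In the first two steps $\phi$ may be replaced by any translate supported in $\D_R$. The errors $o(1)$ tend to zero as $R\to\infty$, uniformly in all other parameters.

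Let $d_1$ and $d_2$ be the mollifications at unit scale of $|x|\wedge3R$ and $||x|-R|$. Set
\[
Y_1=e^{\nu_1(d_1-2R)},\qquad Y_2=R^{1/4}e^{-\nu_1d_2},\qquad b_i=\cL Y_i .
\]
For small $\nu_1>0$ we have $\cM Y_i\lesssim Y_i$ and $\frac12m^2Y_i\le b_i\le2m^2Y_i$. In particular,
\begin{equation}\label{e:fields}
Y_1\gtrsim e^{\nu_1R}\text{ on }\partial\D_{3R},\qquad Y_1\le1,\ b_1\le b_2\text{ on }\D_R\cup\partial\D_R,\qquad\|b_2\|_2\lesssim R^{3/4}.
\end{equation}

\emph{Step 1: domination by $\mu^{b_1}$.} We show that for $t\ge T(A,R)$
\begin{equation}\label{e:step1}
\E\la u(t),\phi\ra\le\mu^{b_1}(\la\varphi,\phi\ra)+o(1).
\end{equation}
We take $t$ to be an integer. For other $t$, shift the time blocks below.

Fix a nonzero $\psi\ge0$ in $C_c^\infty((0,1))$. Let $\psi_R\ge0$ be a smooth cutoff with bounded derivatives which equals one on $\D_{4R}$ and is supported in $\D_{5R}$. For $n\ge0$, let $e_n$ be $\psi(t-n)\psi_R(x)$ normalised in $L^2$, and let $g_n=\la\zeta_\e,e_n\ra$. Let $\bar g_n$ be standard Gaussians, independent of each other and of all the fields.

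We construct a solution $\bar u$ with field $b_1$, started from $Y_1$ at a time $-T'$. Proceeding block by block, we drive it with the noise
\[
\zeta_\e+\sum_{n\ge0}s_ne_n,\qquad s_n=\mathbf 1_{O_n^c}(\bar g_n-g_n),\qquad O_n=\{u(n)\le\bar u(n)\text{ on }\D_{3R}\}.
\]
In words, when the two solutions are not ordered, we resample one Gaussian coordinate of the next block. Since $O_n$ is determined by the past, this noise is again white.

Let $Y=G*\sum_ns_ne_n$ and $\Gamma_n=\sum_{n'}e^{-\nu|n-n'|}(|g_{n'}|+|\bar g_{n'}|)$. On $[n,n+1]$ we have $\cM Y\lesssim\Gamma_n/R$. Let $\cZ^*_n$ be the supremum of $\cZ_0+\cZ_{-T'}$ over $[n,n+1]\times(\D_{3R}\cup\partial\D_{3R})$. Apply Lemma~\ref{l:longtime} to $u$, and to $\bar u$ with $Y_1+Y$ in place of $Y$. For $n\ge n_0(A,R)$ we get, on this set,
\begin{equation}\label{e:gap}
\bar u-u\ge\tfrac12Y_1+Y-\cZ_n^*-C(1+\Gamma_n/R)^{1-\bd/2}.
\end{equation}

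Suppose that $O_n$ holds. The two noises then agree on $[n,n+1]$. By comparison, $O_{n+1}$ can only fail if $u>\bar u$ somewhere on $[n,n+1]\times\partial\D_{3R}$. By \eqref{e:fields} and \eqref{e:gap}, this forces $\cZ_n^*+\Gamma_n\gtrsim e^{\nu_1R}$. Hence
\begin{equation}\label{e:lose}
\PP(O_n\cap O_{n+1}^c)\le\exp(-e^{cR}).
\end{equation}

Next let $\mathcal G_n=\{\cZ_n^*+\Gamma_n-|\bar g_n|\le R\}$, so that $\PP(\mathcal G_n^c)\le e^{-R^c}$. The event $\mathcal G_n\cap O_n^c$ is independent of $\bar g_n$. Suppose that it holds and that $\bar g_n\in[R^3,R^3+1]$. On $\D_{3R}$ we have $(G*e_n)(n+1)\gtrsim1/R$, so $Y(n+1)\gtrsim R^2$ there, while $\Gamma_n/R\lesssim R^2$. The right hand side of \eqref{e:gap} is then positive at time $n+1$, so $O_{n+1}$ holds.

The probability $\pi_R$ that $\bar g_n\in[R^3,R^3+1]$ is at least $e^{-R^6}$. With $q_n=\PP(O_n^c)$, we have shown that
\[
q_{n+1}\le q_n-\pi_R(q_n-e^{-R^c})+\exp(-e^{cR}).
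\]
The last term is much smaller than $\pi_Re^{-R^c}$. Therefore $q_n\le3e^{-R^c}$ for $n\ge T(A,R)$.

By \eqref{e:longtime}, $\la u(n),\phi\ra$ and $\la\bar u(n),\phi\ra$ are bounded in $L^2$. By Cauchy--Schwarz,
\[
\E\la u(n)-\bar u(n),\phi\ra\lesssim q_n^{1/2}.
\]
Letting $T'\to\infty$ with $\e$ and $L$ fixed gives \eqref{e:step1}.

\emph{Step 2: reducing the field.} Run the dynamics with fields $b_1$ and $b_2$ from $Y_1$ and $Y_2$ at time $-T'$, with the same noise. On $\partial\D_R$ at time zero, \eqref{e:longtime} shows that the second solution minus the first is at least $cR^{1/4}-2\cZ_{-T'}$. Let $T'\to\infty$ along a subsequence. We obtain a coupling $(\varphi_1,\varphi_2)$ of $\mu^{b_1}$ and $\mu^{b_2}$ such that $\varphi_1\le\varphi_2$ on $\partial\D_R$ with probability at least $1-e^{-R^c}$.

Let $m_i$ be the conditional expectation of $\la\varphi,\phi\ra$ under $\mu^{b_i}$ given the values on $\partial\D_R$. Since $b_1\le b_2$ on $\D_R$, we have $m_1(\varphi_1)\le m_2(\varphi_2)$ on the above event. By \eqref{e:longtime} and Jensen's inequality, $\|m_i(\varphi_i)\|_{L^2}\lesssim R$. Cauchy--Schwarz gives
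\[
\mu^{b_1}(\la\varphi,\phi\ra)\le\mu^{b_2}(\la\varphi,\phi\ra)+o(1).
\]

\emph{Step 3: averaging.} Translate $u_0$ and $\phi$ by $y\in\D_{R/2}$. This multiplies $\|u_0\|_\eta$ by at most $CR^2$. So for $t\ge T(CR^2A,R)$ the first two steps give
\[
\E\la u(t),\phi\ra\le\mu^{b_2}(\la\varphi,\phi(\cdot-y)\ra)+o(1).
\]
The average of $\phi(\cdot-y)$ over $y\in\D_{R/2}$ has $L^2$ norm $O(1/R)$. By Lemma~\ref{l:gauss} and \eqref{e:fields},
\[
\E\la u(t),\phi\ra\le CR^{-1/4}+o(1).
\]
We conclude by taking $R$ large.
\end{proof}

\subsection{Proof of Theorem~\ref{t:erg}}\label{s:ergproof}
Let $u,u'$ be lattice solutions with the same noise and with data of norm at most $A$. By Lemma~\ref{l:linear} and \eqref{e:apriori}, both $\|u(1)\|_\eta$ and $\sup_x\la x\ra^{-2}|u(1,x)-u'(1,x)|$ are tight. Hence so are the norms of $u(1)\vee u'(1)$ and $u(1)\wedge u'(1)$.

Restart the equation at time one from these two configurations, and call the solutions $u^+$ and $u^-$. By comparison, $|u-u'|\le u^+-u^-$. Proposition~\ref{p:mag}, applied conditionally on the past, shows that $\la u^+(t)-u^-(t),\phi\ra$ tends to zero in probability as $t,L\to\infty$, uniformly in $\e$ and in the data. With the weight of Lemma~\ref{l:longtime}, the continuity statement of Proposition~\ref{p:apriori} upgrades this. For every compact set $\mathcal K$ and every $\kappa>0$,
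\begin{equation}\label{e:sync}
\lim_{t\to\infty}\ \limsup_{\e\to0,\,L\to\infty}\ \sup_{\|u_0\|_\eta,\|u_0'\|_\eta\le A}\PP\Big(\sup_{\mathcal K}|u(t)-u'(t)|>\kappa\Big)=0 .
\end{equation}
The proof of Theorem~\ref{t:main} gives joint convergence of $(u,u')$, so the first claim follows. It implies that there is at most one invariant measure.

Write $\mu_{\e,L}$ for the lattice measure $\mu^0$. By Lemma~\ref{l:gauss} and the usual Kolmogorov argument, $\|\varphi\|_\eta$ is tight under these measures. Apply \eqref{e:sync} with $u_0\sim\mu_{\e,L}$ and $u_0'=0$. For fixed $t$, the law of $u'(t)$ converges by Theorem~\ref{t:main}. It follows that every limit point of $\mu_{\e,L}$ is the limit as $t\to\infty$ of the law of the continuum solution started from zero. So $\mu_{\e,L}$ converges to a measure $\mu$. By Skorokhod's theorem and Theorem~\ref{t:main}, the stationary lattice processes converge to the process started from $\mu$. That process is therefore stationary and reversible.

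The Gaussian bound and reflection positivity are inherited from the lattice, where we may take $L/\e$ even. Choosing $\rho$ radial shows that the dynamic is Euclidean covariant. By uniqueness, $\mu$ is Euclidean invariant.

Finally, let $u^T$ be the value at time zero of the solution started from zero at time $-T$. For $T'>T$, compare both $u^T$ and $u^{T'}$ with the stationary solution started at time $-T'$. The first claim shows that $u^T$ is Cauchy in probability. Its limit has law $\mu$ and is a translation covariant function of $\zeta$. Since white noise is mixing, so is $\mu$. \qed

\section{Estimating the effective nonlinearity}\label{s:stoch}
In this section we prove Theorem~\ref{t:force}. We fix a slope $p\in\R^2$, and \emph{all bounds are uniform in $p$}.

\subsection{Kernels and charge cancellation}
An \emph{$n$-kernel} is a family $X=(X^\sigma)$ of distributions on $(\R^3)^n$, indexed by charges $\sigma\in\{\pm1\}^n$. It defines the functional
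\[
X[\varphi](\phi)=\sum_\sigma X^\sigma\Big(\phi(z_1)\,e^{i\beta\sum_l\sigma_l\varphi(z_l)}\Big).
\]
The total charge is $q=\sum_l\sigma_l$, and $\sigma$ is \emph{neutral} if $q=0$. We set
\[
E_k=e^{i\beta\sum_l\sigma_l\Phi_k(z_l)},\qquad W_k=\E E_k,\qquad E_{j,k}=\prod_{j<l<k}E_l,\qquad W_{j,k}=\E E_{j,k}.
\]
For a test function $\Psi$ and neutral $\sigma$ we define the Taylor polynomial
\[
\cT\Psi(z_1,\dots,z_n)=\Psi(z_1,\dots,z_1)+\sum_{l\ge2}(x_l-x_1)\cdot\nabla_{x_l}\Psi(z_1,\dots,z_1).
\]
For $q\ne0$ we set $\cT=0$.

We now construct kernels $\bF_k^{(n)}$ that represent $\varphi\mapsto F_k^{(n)}[p\cdot x+\varphi]$. We start from
\[
\bF^{(1),\pm}_{J+1}=\mp\frac{c_\e}{2i}e^{\pm i\beta p\cdot x}\,dz,\qquad\bF_{J+1}^{(n)}=0\quad(n\ge2).
\]
Replace $\varphi$ by $p\cdot x+\varphi+\Phi_k$ in \eqref{e:flow} and expand the exponentials in $s$. This shows that $F^{(n)}_{k-1}$ is represented by $\bF^{(n)}_kE_k+\bB_k^{(n)}$. Here $\bB_k^{(1)}=0$, and $\bB_k^{(n)}$ is a fixed finite linear combination of kernels
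\begin{equation}\label{e:B}
\bF^{(n_0)}_{k-1}(\mathbf z)\prod_{a=1}^{A}i\beta\sigma_{l_a}\,G_k(z_{l_a}-y^a_1)\,\big(\bF_k^{(n_a)}E_k\big)(\mathbf y^a),\qquad A\ge1,\quad n_0+\dots+n_A=n ,
\end{equation}
whose first variable is $z_1$. We define
\begin{equation}\label{e:rec}
\bF^{(n)}_{k-1}=\bF^{(n)}_kE_k+\bB^{(n)}_k-\mathbf 1_{k\le J}\;\E\big[\bF^{(n)}_kE_k+\bB^{(n)}_k\big]\circ\cT .
\end{equation}
The next lemma says that the subtraction is free.

\begin{lemma}\label{l:cancel}
The last term in \eqref{e:rec} defines the zero functional. Consequently
\[
\bF_k^{(n)}[\varphi]=F_k^{(n)}[p\cdot x+\varphi].
\]
\end{lemma}

\begin{proof}
Let $\iota(t,x)=(t,-x)$. We claim that $\bF_k^{-\sigma}$ equals $-\iota_*\bF_k^\sigma$ evaluated on the fields $-\Phi_l\circ\iota$. This holds for $k=J+1$. It is preserved by \eqref{e:rec}, for the following reasons. The kernel $G_k$ is even, and $\cT$ commutes with $\iota$. Each factor of the product in \eqref{e:B} changes sign twice. Finally, $(-\Phi_l\circ\iota)_l$ has the same law as $(\Phi_l)_l$.

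So the expectation $X$ in \eqref{e:rec} satisfies $X^{-\sigma}=-\iota_*X^\sigma$. For neutral $\sigma$ it is invariant under translations of $\R\times\X$, since the phases produced by $p$ cancel. The recursion never differentiates a test function in $z_1$, so in that variable $X$ is a measure on $\R\times\X$. Hence there are constants $c^\sigma$ and $\kappa_l^\sigma$ such that, for every test function $g$,
\[
X^\sigma(g(z_1))=c^\sigma\int g\,dz,\qquad X^\sigma\big(g(z_1)(x_l-x_1)\big)=\kappa^\sigma_l\int g\,dz .
\]
The symmetry gives $c^{-\sigma}=-c^\sigma$ and $\kappa_l^{-\sigma}=\kappa_l^\sigma$. The functional defined by $X\circ\cT$ is
\[
\sum_{\sigma\text{ neutral}}\Big(c^\sigma+i\beta\sum_{l\ge2}\sigma_l\,\kappa_l^\sigma\cdot\nabla\varphi\Big),
\]
and the terms $\sigma$ and $-\sigma$ cancel. The second claim follows by induction, because the functional defined by $\bB_k^{(n)}$ depends only on the functionals of lower order.
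\end{proof}

\subsection{Summing over scales inductively}
For an $n$-kernel we define $|X|_{k,z}$ as for a distribution. We use test functions $\Psi$ on $(\R^3)^n$ that are supported in $\{z_1\in B(z,2^{-k})\}$, and we maximise over $\sigma$. For a family of random kernels we write $X_k=\cO(a_k)$ if the following three properties hold.
\begin{enumerate}
\item $X_k$ is supported where $|z_l-z_1|\le C2^{-k}$ for all $l$.
\item Its restriction to $\{z_1\in U\}$ is a function of the fields $(\Phi_l)_{l\ge k}$ on the $C2^{-k}$-neighbourhood of $U$.
\item For some order $r$ of the test functions, $a_k^{-1}|X_k|_{k,z}$ has stretched exponential tails, uniformly in $k,z,p,\e$ and $L$.
\end{enumerate}

\begin{proposition}\label{p:kernels}
For $n\le N$ and $k\le J$, one has $\bF_k^{(n)}=\cO(4^k2^{-kn\delta})$, with an order $r$ that depends only on $n$.
\end{proposition}

\begin{proof}
First take $k=J$. We have $|c_\e|\lesssim4^J2^{-J\delta}$, $\|G_{J+1}\|_{L^1}\lesssim4^{-J}$ and $|E_{J+1}|=1$. By induction on $n$, $\bF_J^{(n)}$ is a measure, and the $z_1$-marginal of its total variation has density at most $C4^J2^{-Jn\delta}$. No smoothness of $G_{J+1}$ or $\Phi_{J+1}$ is used here.

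For the other scales we argue by induction on $n$, and drop $n$ from the notation. Properties 1 and 2 are clear from \eqref{e:rec}. Note that $\bF_k$ depends only on $(\Phi_l)_{l>k}$. In \eqref{e:B} all factors have order less than $n$, and each pairing with $G_k$ gains a factor $4^{-k}$. So the induction hypothesis and H\"older's inequality give
\begin{equation}\label{e:Bbound}
\bB_k=\cO(4^k2^{-kn\delta}).
\end{equation}
For $n\ge2$ this includes $\bB_{J+1}=\bF_J$. Below, a bar denotes expectation, and $j<J$.

\emph{Step 1: the mean.} For $n=1$, $\bar\bF_j=\bF_{J+1}\exp(-\frac{\beta^2}2\sum_{l>j}v_l)$. By Lemma~\ref{l:noise} and \eqref{e:standing}, its size is at most
\[
C2^{J(2-\delta)}2^{-\beta'(J-j)}\le C2^{j(2-\delta)}.
\]

For $n\ge2$, independence gives $\bar\bF_{k-1}=(\bar\bF_kW_k+\bar\bB_k)\circ(1-\cT)$ for $k\le J$. For any smooth $W$ we have $\cT(W(1-\cT)\Psi)=0$. Iterating therefore yields
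\begin{equation}\label{e:mean}
\bar\bF_j(\Psi)=\sum_{k=j+1}^{J+1}\bar\bB_k\big(W_{j,k}\,(1-\cT)\Psi\big).
\end{equation}
We estimate the test functions at scale $k$, on the set where $|z_l-z_1|\le C2^{-k}$ for all $l$. Let $l<k$. The function
\[
\operatorname{Var}\Big(\sum_a\sigma_a\Phi_l(z_a)\Big)-q^2v_l
\]
vanishes on the diagonal of $(\R\times\X)^n$, and its derivatives of order $\alpha$ are $O(2^{l|\alpha|})$. So its norm at scale $k$ is $O(2^{l-k})$, which is summable over $l<k$. By Lemma~\ref{l:noise},
\[
\|W_{j,k}\|_k\lesssim2^{-\beta'q^2(k-j)}.
\]

Let $\|\Psi\|_j\le1$. If $q\ne0$, then \eqref{e:Bbound} and \eqref{e:coarse} show that the $k$th term of \eqref{e:mean}, multiplied by $16^j$, is
\[
O\big(4^k2^{-kn\delta}2^{-\beta'(k-j)}\big).
\]
This decays geometrically in $k$, since $2-n\delta-\beta'\le-\delta$. If $q=0$, Taylor's formula gives $\|(1-\cT)\Psi\|_k\lesssim4^{j-k}$, at the cost of two more derivatives. The corresponding term is then $O(4^j2^{-kn\delta})$. In both cases we can sum over $k$, and $\bar\bF_j=\cO(4^j2^{-jn\delta})$.

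\emph{Step 2: the fluctuation.} Set $\bM_{J+1}=\bF_J-\bar\bF_J$, and for $k\le J$ set
\[
\bM_k=\bar\bF_k(E_k-W_k)+\bB_k-\bar\bB_k .
\]
These kernels are centred. By Step 1 and \eqref{e:Bbound}, $\bM_k=\cO(4^k2^{-kn\delta})$. The subtracted term in \eqref{e:rec} is deterministic, so
\[
\bF_{k-1}-\bar\bF_{k-1}=(\bF_k-\bar\bF_k)E_k+\bM_k .
\]
Consequently
\begin{equation}\label{e:fluct}
\bF_j-\bar\bF_j=\sum_{k=j+1}^{J+1}\bM_kE_{j,k}.
\end{equation}

Fix a deterministic test function $\Psi$ at scale $j$. Using a partition of unity at scale $2^{-k}$ in $z_1$, write $\bM_k(E_{j,k}\Psi)$ as a sum of $O(16^{k-j})$ terms $\xi_y$. Condition on $(\Phi_l)_{l<k}$. The $\xi_y$ are then centred. By property 2 and the finite range of the fields, they split into a bounded number of families of independent variables.

On a ball of radius $C2^{-k}$, the norm $\|E_{j,k}\|_k$ is bounded by a polynomial in $\sum_{l<k}2^{l-k}\|\Phi_l\|_l$. So it has stretched exponential tails, and
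\[
\|\xi_y\|_{L^s}\le Cs^C16^{-k}4^k2^{-kn\delta}.
\]
The Marcinkiewicz--Zygmund inequality, applied conditionally, and Minkowski's inequality give
\[
16^j\,\|\bM_k(E_{j,k}\Psi)\|_{L^s}\le Cs^C\,16^j\,4^{k-j}\,16^{-k}\,4^k2^{-kn\delta}=Cs^C4^j2^{-kn\delta}.
\]

To take the supremum over $\Psi$, expand it in a Fourier series on a box of parabolic size $C2^{-j}$ in $(\R^3)^n$. Apply the last bound to each Fourier mode multiplied by a fixed cutoff. The series converges if the order $r$ is increased by an amount that depends only on $n$. Summing over $k$ completes the induction.
\end{proof}

We now fix $r$ so that Proposition~\ref{p:kernels} holds with order $r-2$ for all $n\le N$. Then we fix $\bar r$ larger than the number of derivatives of the kernels and fields used in this paper.

\subsection{Proof of Theorem~\ref{t:force}}
Define $\cN(z)$ as one plus the supremum of
\[
(1+k)^{-K_0}\Big(\|\Phi_k\|_{k,B(z',2^{-k})}+4^{-k}2^{kn\delta}|\bF_k^{(n)}|_{k,z'}\Big).
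\]
The supremum is over $k\le J$, $n\le N$, $z'\in B(z,C)$, and slopes $p\in2^k\Z^2$ with $|p|\le C8^k$. For each $k$ it is controlled by a maximum of $O(2^{Ck})$ variables with uniform stretched exponential tails. By a union bound, $\cN$ has such tails if $K_0$ is large.

Let $[\varphi]_{k,B}\le M$. If $M\le2^k$, let $p$ be the point of $2^k\Z^2$ closest to $\nabla\varphi(z')$. Otherwise let $p=0$. In both cases $\tilde\varphi=\varphi-p\cdot x$ satisfies
\[
|\partial^\alpha\tilde\varphi|\lesssim M^22^{k|\alpha|}\quad\text{on }B,\qquad1\le|\alpha|\le r .
\]
By Lemma~\ref{l:cancel}, $F_k^{(n)}[\varphi]=\bF_k^{(n)}[\tilde\varphi]$. Each derivative in a direction $\psi$ multiplies the test function by $i\beta\sum_l\sigma_l\psi(z_l)$. So for any fixed $i$,
\begin{equation}\label{e:orders}
|D^iF_k^{(n)}[\varphi](\psi_1,\dots,\psi_i)|_{k,z'}\le(CM\cN(z)(1+k))^C\,4^k2^{-kn\delta}\prod_l\|\psi_l\|_{k,B}.
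\end{equation}
This gives \eqref{e:Fbound}.

By \eqref{e:flow},
\[
H_k=\frac1{N!}\int_0^1(1-s)^N\partial_s^{N+1}H_k^s\,ds .
\]
The derivative $\partial_s^iF_k^s$ contains only orders $n\ge i$. So the chain rule and \eqref{e:orders} bound $H_k$ and $DH_k$ by $\mathcal P\,4^k2^{-k(N+1)\delta}$. As $N\delta\ge2$, this is \eqref{e:Hbound}. For $H_{J+1}$ the same computation applies with supremum norms and the total variation bound on $\bF_J$.

It remains to prove convergence. We show by induction on $n$ that, for fixed $j$ and $p$, the kernel $\bF_j^{(n)}$ converges in every $L^s$, in the local norms above. By the induction hypothesis and Lemma~\ref{l:kernels}, each $\bB_k^{(n)}$ converges. For $n=1$, the mean converges because Lemma~\ref{l:noise} shows that $c_\e\exp(-\frac{\beta^2}2\sum_{l>j}v_l)$ tends to $\lambda$ times a constant that does not depend on the regularisation. Hence each term of \eqref{e:mean}, and then each term of \eqref{e:fluct}, converges. The tails of both series are small uniformly in $\e$, by the proof of Proposition~\ref{p:kernels}.

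The limits depend only on $\lambda$ and the limiting fields, and they vanish when $\lambda=0$. The bounds of Proposition~\ref{p:kernels}, Lemma~\ref{l:cancel} and \eqref{e:flow} all pass to the limit. So the first part of this proof applies to $\e=0$ as well. \qed

\appendix
\section{Additional lemmas}\label{s:app}
We write $\varpi=(\omega,\xi)$ for the Fourier variable and $|\varpi|=|\omega|^{1/2}+|\xi|$. The symbol of $\cL$ is $\hat\cL=i\omega+A(\xi)+m^2$. Here $A(\xi)=|\xi|^2/2$ in the continuum, and $A(\xi)=\e^{-2}\sum_l(1-\cos\e\xi_l)$ with $\xi\in[-\pi/\e,\pi/\e]^2$ on the lattice.

\begin{proof}[Proof of Lemma~\ref{l:kernels}]
The continuum bounds are classical. On the lattice,
\[
\operatorname{Re}A(\xi+iy)\ge c|\xi|^2-|y|^2\qquad(|y|\le1/\e).
\]
Shift the contour in the Fourier integral for $G$ by a vector $y$ parallel to $x$. For $0<t\le1$, the choice $|y|=(t+\e^2)^{-1/2}$ bounds time derivatives and finite differences of total order $|\alpha|$ by
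\begin{equation}\label{e:latticeheat}
C(t+\e^2)^{-1-|\alpha|/2}e^{-|x|/\sqrt{t+\e^2}}.
\end{equation}
For $t\ge1$ take $|y|=a$. The $i$th time derivative of $G$ at $t=0$ vanishes when $|x|>i\e$. So $G$ has any prescribed number of continuous derivatives on $\{|z|\ge C_0\e/8\}$ if $C_0$ is large. This gives \eqref{e:heat}, and the bounds on $G_k$ and $S_k$ follow. The $L^1$ bound holds because $\int G(t,x)\,dx\le1$. For fixed $t>0$ the Fourier integrals converge by dominated convergence. Together with the uniform bounds, this proves the last claim.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:noise}]
We first treat the lattice and the case $\e=0$, with $L=\infty$. Let
\[
s_k=|1-\hat S_k|^2=|\hat\cL|^2|\hat G_{>k}|^2 .
\]
By Lemma~\ref{l:kernels}, $s_k\le\bar s$ for some constant $\bar s\ge2$. For a large integer $P$, the polynomial $\mathfrak p(s)=(1-s)^2(1-s/\bar s)^P$ takes values in $[0,1]$ on $[0,\bar s]$, and $\mathfrak p(0)=1$. Define
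\[
\Theta_j=\prod_{j\le k\le J}\mathfrak p(s_k),\qquad\Theta_{J+1}=1 .
\]
These functions are even in $\xi$ and increase with $j$. We have $1-\mathfrak p(s)\lesssim s$, $|\hat G_{>k}|\lesssim4^{-k}$ and $\mathfrak p(s_j)\lesssim|\hat S_j|^2$. So for $j\le J$, with $r'$ as large as we wish,
\begin{equation}\label{e:Theta}
1-\Theta_j\lesssim16^{-j}|\hat\cL|^2,\qquad\Theta_j\lesssim(1+2^{-j}|\varpi|)^{-r'} .
\end{equation}
Moreover $\Theta_j$ is the Fourier transform of a distribution supported in $B(0,C2^{-j})$, because the ranges of its factors are summable.

Let $\zeta_0$ have spectral density $\Theta_0$, and let $\Phi_k$ have spectral density
\[
|\hat\cL|^{-2}(\Theta_k-\Theta_{k-1})=|\hat G_{>k-1}|^2\;\frac{1-\mathfrak p(s_{k-1})}{s_{k-1}}\;\Theta_k\ \ge0 .
\]
Then $\zeta_0+\cL\Phi$ is a white noise. The middle factor is a polynomial in $s_{k-1}$, so the covariance of $\Phi_k$ has range $C2^{-k}$. For $k\le J$ the density is $O(16^{-k}(1+2^{-k}|\varpi|)^{-r'})$. The second claim then follows from Sobolev embedding.

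For the third claim, \eqref{e:Theta} allows us to replace $\Theta_k-\Theta_j$ by the indicator of $\{2^j\le|\varpi|\le2^k\}$, with a bounded error in the integral. On this set
\[
|\hat\cL|^{-2}=(\omega^2+|\xi|^4/4)^{-1}\big(1+O(|\varpi|^{-2}+\e^2|\varpi|^2)\big).
\]
The integral of $(2\pi)^{-3}(\omega^2+|\xi|^4/4)^{-1}$ over a dyadic annulus is $\log2/2\pi$, which proves the claim.

The quantity $\sigma_\e^2-\sum_lv_l$ is $(2\pi)^{-3}$ times the integral of
\[
(\omega^2+(A+1)^2)^{-1}-(1-\Theta_0)|\hat\cL|^{-2}=O((1+|\varpi|)^{-6}).
\]
Dominated convergence gives its limit, and also the convergence of the covariances. Convergence in law of the fields follows from the second claim.

For the mollified equation, convolve the fields for $\e=0$ with $\rho_\e$, and collect all those with $k>J$ into $\Phi_{J+1}$. This multiplies the spectral densities by $|\hat\rho_\e|^2$. That factor is even in $\xi$, equals $1+O(\e|\varpi|)$, and decays rapidly for $|\varpi|\ge1/\e$. So all claims persist, and the fields now converge in probability. For finite $L$, periodise the covariances. Their ranges are finite, so the local laws do not change.
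\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:linear}]
For $t\le1$, write $P_t=P_{t/2}P_{t/2}$ and put the derivatives on the first factor. The bound on $P_tu_0$ then follows from \eqref{e:latticeheat} or its continuum analogue. For $t\ge1$, apply $P_{t-1}$ to the bound at time one.

Since $\Phi_k$ has bounded variance and range $C2^{-k}$,
\[
\operatorname{Var}\big(\partial^\alpha P_t\Phi_k(0)(x)\big)\lesssim(t\wedge1)^{-|\alpha|}\big(1\wedge4^{-k}/t\big).
\]
The sum over $k$ is $O((t\wedge1)^{-|\alpha|}\log(2+1/t))$. Apply Sobolev embedding on parabolic cubes of size $\sqrt{t\wedge1}$, and take a union bound over the cubes. As $\eta<0$, this gives the bound on $P_t\Phi(0)$ and the tightness of $\|\Phi(t)\|_\eta$. The term containing $\zeta_0$ is a smooth Gaussian field. Its derivatives have bounded variance if $m>0$, and variance $O((1+t)^2)$ if $m=0$.

For fixed $t>0$ the above variances are summable in $k$, uniformly in $\e$. So the convergence of $h$ follows from that of the individual fields and of the heat kernels.
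\end{proof}

\end{document}
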